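\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage{fullpage}
\usepackage[round]{natbib}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Nvol}{N_{\mathrm{vol}}}
\newcommand{\Nlc}{N_{\mathrm{lc}}}
\newenvironment{prooftitle}[1]
  {\medskip\noindent\textsc{Proof #1}\par\nobreak\noindent\ignorespaces}
  {\hfill$\Box$\par\medskip}

\begin{document}

\title{Smoothed transport estimation of volumes, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study how many uniformly distributed observations are needed to estimate the volume of a convex body in $\R^d$. For a fixed relative error, we show that the answer lies between $\exp(c\sqrt{d\log d})$ and $\exp(C\sqrt{d}\log d)$. The best previous bounds known to us were $\exp(d^{\gamma})$, for a small $\gamma>0$, and $\exp(Cd)$. The volume is therefore much easier to estimate than the body itself. Our estimator is based on a Gaussian smoothing of an optimal transport map, which shrinks the distribution in the convex order and makes it close to a polynomial image of a Gaussian vector. It also estimates the normalising constant of any log-concave function whose values are seen only at the sample points. We give applications to marginal likelihoods and to entropy, and prove that without these function values the entropy of a log-concave density requires exponentially many observations.
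\end{abstract}

\section{Introduction}
\label{Sec:Intro}

The volume of a high-dimensional convex body has long been a test case for the power of random sampling. \citet{DFK1991} showed that it can be approximated in polynomial time by an algorithm that may ask whether points of its own choosing belong to the body. In the statistical version of the problem there is no such choice: we are given independent observations, uniformly distributed on an unknown convex body $K\subseteq\R^d$, and must estimate its volume $|K|$. Answering a question discussed by \citet{GoyalRademacher2009}, \citet{Eldan2011} proved that $\exp(d^{\gamma})$ observations do not determine $|K|$ to within a constant factor, where $\gamma>0$ is a small absolute constant. In the other direction, the convex hull of $e^{cd}$ observations fills a proportion $e^{-O(d)}$ of $K$ \citep{GiannopoulosTsolomitis2003}, so counting how many further observations fall in this hull solves the problem with sample size $e^{O(d)}$. As far as we are aware, neither bound has been improved.

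There are several reasons for wishing to close this gap:
\begin{enumerate}[(a)]
\setlength{\itemsep}{0pt}
\item the volume is the most basic functional of a convex support, and its minimax theory in fixed dimension says little about how the sample size must grow with $d$;
\item estimating $K$ itself needs exponentially many observations \citep{KDR2019}, and it is natural to ask whether a single number can be obtained much more cheaply;
\item the same problem arises when a marginal likelihood is estimated from stored posterior draws; see Section~\ref{Sec:Marginal}.
\end{enumerate}

We show that the required sample size is $\exp(d^{1/2+o(1)})$. More precisely, for relative error $\epsilon$, its logarithm is of order $\sqrt{d\log(d/\epsilon)}$, up to a factor of at most $\sqrt{\log d}$. This holds from constant $\epsilon$ down to exponentially small $\epsilon$.

Our method shares two ingredients with the smoothed log-concave maximum likelihood estimator of \citet{ChenSamworth2013}. Their construction rests on two facts. The log-concave maximum likelihood estimator is less dispersed than the data in the convex order \citep[Remark~2.3]{DSS2011}, and Gaussian convolution turns it into a real analytic function while respecting log-concavity. They tune the convolution so as to cancel the loss of dispersion. For our problem this loss is an asset, because a distribution that lies below the uniform distribution on $K$ in the convex order is certain to be supported in $K$. We apply the Gaussian convolution to a transport map rather than to a density, so that a single operation produces both the convex ordering and the analyticity. This is described in Section~\ref{Sec:Basic}.

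The estimator is constructed in Section~\ref{Sec:Construction}, and the upper bound is given in Section~\ref{Sec:Theory}. Both are stated for the normalising constant of a general log-concave function. Section~\ref{Sec:Lower} presents the lower bound, which remains of order $\exp(c\sqrt d)$ even when an error factor of $e^{\sqrt d}$ is tolerated. Section~\ref{Sec:Applications} treats marginal likelihoods and entropy. The Appendix contains the proofs, together with statements of the published results on which they rely.

Volume estimation in fixed dimension has been studied by \citet{Gayraud1997} and \citet{BaldinReiss2016}. Lower bounds for estimating a convex body in high dimensions are due to \citet{GoyalRademacher2009} and \citet{KDR2019}. Our estimator uses the reciprocal importance sampling identity of \citet{GelfandDey1994}, which generalises the harmonic mean estimator of \citet{NewtonRaftery1994}; data-driven choices of the auxiliary density appear in \citet{RobertWraith2009} and \citet{McEwen2021}. Averaging transport maps and using the concavity of the log-determinant is a device from \citet{McCann1997}, used for barycentres by \citet{AguehCarlier2011}. Hermite truncation was used by \citet{KOS2008} to learn convex sets from labelled Gaussian data, at a cost that is also $\exp(d^{1/2+o(1)})$; there the reference measure is known and the exponent comes from Gaussian surface area. Finally, our lower bound follows the strategy of \citet{Eldan2011}, who compared two families of randomly truncated bodies whose observations have almost the same one-point density. What is new in it is a model in which the two densities can be made exactly proportional outside a very small set.

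\section{The smoothed transport estimator}
\label{Sec:Estimator}

\subsection{Definition and basic properties}
\label{Sec:Basic}

Throughout, $d\geq2$, and $c,C$ denote positive absolute constants whose values may change between appearances. We write $B$ for the closed Euclidean unit ball, $Z$ for a standard normal vector in $\R^d$ and $\phi$ for its density. For $Q:\R^d\to\R^d$, let $\|Q\|_\phi=\{\E\|Q(Z)\|^2\}^{1/2}$. Inequalities between symmetric matrices refer to the non-negative definite ordering.

Let $\mathcal F$ be the class of upper semi-continuous log-concave densities on $\R^d$. For unknown $f\in\mathcal F$ and $\theta>0$, we observe independent pairs
\begin{equation}
\label{Eq:Model}
(X_i,Y_i),\qquad X_i\sim f,\qquad Y_i=\theta f(X_i),
\end{equation}
and wish to estimate $\theta$. If $f$ is uniform on a convex body $K$ and $\theta=|K|$, then every $Y_i$ equals one, and this is the volume problem. For $\epsilon>0$, let $\Nlc(d,\epsilon)$ be the smallest sample size at which some (possibly randomised) estimator satisfies
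\begin{equation}
\label{Eq:Goal}
\Prob\bigl\{|\log(\hat\theta/\theta)|\leq\epsilon\bigr\}\geq2/3
\end{equation}
for all $(f,\theta)$. Define $\Nvol(d,\epsilon)$ in the same way, but requiring~\eqref{Eq:Goal} only for volumes of convex bodies. Thus $\Nvol\leq\Nlc$.

For any density $g$, we have
\begin{equation}
\label{Eq:GD}
\E\biggl\{\frac{g(X_1)}{Y_1}\biggr\}=\frac1\theta\int_{\{f>0\}}g\leq\frac1\theta,
\end{equation}
with equality when $g$ vanishes outside the support of $f$. If $g\leq\Lambda f$, then the expectation can be estimated to constant relative accuracy from $O(\Lambda^2)$ observations. Since no $g$ overshoots in~\eqref{Eq:GD}, we may maximise over a list of candidates without knowing which of them is suitable. We therefore need a short list of densities such that every $f$ dominates one of them, approximately and with a moderate value of $\Lambda$.

Convolving $f$ with a Gaussian density does not provide such a candidate, because it moves mass outside the support. Instead, let $T$ be the Brenier map of $f$, that is, the gradient of a convex function for which $T(Z)$ has density $f$. For $t\in(0,1/2]$, define the \emph{smoothed transport map}
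\begin{equation}
\label{Eq:Tt}
T_t(z)=\E\,T\bigl(\sqrt{1-t}\,z+\sqrt t\,Z\bigr),\qquad z\in\R^d.
\end{equation}
Up to a rescaling of its argument, $T_t$ is the convolution of $T$ with the $N_d(0,tI)$ density.

\begin{prop}
\label{Prop:Basic}
Let $f\in\mathcal F$ and $t\in(0,1/2]$. Then
\begin{description}
\item[(a)] $\E\,\psi(T_t(Z))\leq\int\psi f$ for every lower semi-continuous convex $\psi:\R^d\to[0,\infty]$;
\item[(b)] $T_t(Z)$ has a density $f_t$ satisfying $f_t(x)\leq e^{2td}f(x)$ for all $x\in\R^d$;
\item[(c)] for every $k\in\mathbb N$, there is a polynomial map $Q^*:\R^d\to\R^d$ of degree at most $k$ with $\|Q^*\|_\phi\leq\|T\|_\phi$ and $\|T_t-Q^*\|_\phi\leq e^{-tk/2}\|T\|_\phi$.
\end{description}
\end{prop}

Part (a) is the analogue of the convex ordering of the log-concave maximum likelihood estimator. Part (b) follows from the same use of Jensen's inequality, applied to $-\log f$, and shows that the shrinkage costs a factor of only $e^{O(td)}$. By part (c), the shrunken distribution is described to high accuracy by roughly $d^{(\log d)/t}$ coefficients. These two costs balance when $t$ is about $d^{-1/2}\log d$, which explains the exponent $1/2$.

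\subsection{Construction and computational issues}
\label{Sec:Construction}

Fix $\epsilon\in(0,1]$, write $L=\log(d/\epsilon)$, and suppose that $L\leq d$. Set
\begin{equation}
\label{Eq:Parameters}
t=\frac12\Bigl(\frac Ld\log\frac{ed}L\Bigr)^{1/2},\qquad
\Lambda=3e^{2td},\qquad
\eta=\frac{\epsilon}{2400d^2},\qquad
k=\biggl\lceil\frac2t\log\frac{\sqrt{3d}}\eta\biggr\rceil.
\end{equation}
Since $x\log(e/x)\leq1$ on $(0,1]$, we have $t\leq1/2$. The polynomial maps from $\R^d$ to $\R^d$ of degree at most $k$ form a Euclidean space of dimension $D=d\binom{d+k}k$ under $\|\cdot\|_\phi$. Let $\mathcal Q$ be an $\eta$-net of the ball of radius $\sqrt{3d}$ in this space, with cardinality $|\mathcal Q|\leq(3\sqrt{3d}/\eta)^D$. Let $W$ be independent of $Z$ and uniform on $[-b,b]^d$, where $b=1/(300d^{3/2})$. For $Q\in\mathcal Q$, the density of $Q(Z)+W$ is
\[
g_Q(x)=(2b)^{-d}\,\Prob\{\|Q(Z)-x\|_\infty\leq b\}.
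\]
None of these objects depends on $f$. The estimator is obtained as follows.
\begin{enumerate}[(a)]
\setlength{\itemsep}{0pt}
\item From a pilot sample of size $n_0=\lceil C_0d^2\rceil$, where $C_0$ is a large absolute constant, compute the mean $\bar X$ and the covariance matrix $\hat\Sigma$ (with divisor $n_0$).
\item Replace each of $n$ further pairs $(X_i,Y_i)$ by $\bigl(\hat\Sigma^{-1/2}(X_i-\bar X),\,(\det\hat\Sigma)^{1/2}Y_i\bigr)$. Conditional on the pilot sample, the new pairs follow model~\eqref{Eq:Model} with the same $\theta$ and an affine image of $f$.
\item Using the new pairs, form the non-decreasing function
\[
\Phi(v)=\max_{Q\in\mathcal Q}\frac1n\sum_{i=1}^n\min\biggl\{\frac{v\,g_Q(X_i)}{Y_i},\,\Lambda\biggr\},\qquad v>0.
\]
\item Return $\hat\theta=\inf\{v>0:\Phi(v)\geq1-\epsilon/4\}$, with $\inf\emptyset=\infty$.
\end{enumerate}
The Brenier map is never estimated; it serves only to show that the list $\{g_Q\}$ is rich enough. Step (c) is an exhaustive search, however, and its running time is doubly exponential in $d^{1/2+o(1)}$. Our results concern sample size, and we make no claim of computational efficiency.

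\subsection{Theoretical performance}
\label{Sec:Theory}

Let $\mathcal F^\circ$ consist of those $f\in\mathcal F$ for which
\[
\int\|x\|^2f(x)\,dx\leq3d
\qquad\text{and}\qquad
\inf_{\|y\|\leq1/30}f(y)\geq2^{-9d}\sup_{x\in\R^d}f(x).
\]
With high probability, steps (a) and (b) place the density in this class. The next result shows that the list contains a suitable candidate for each of its members.

\begin{prop}
\label{Prop:List}
For every $f\in\mathcal F^\circ$, there exists $Q\in\mathcal Q$ such that
\[
\int_{\R^d}\min(g_Q,\Lambda f)\geq1-\epsilon/8.
\]
\end{prop}

This leads to our upper bound.

\begin{thm}
\label{Thm:Upper}
Let $\epsilon\in(0,1]$ with $L=\log(d/\epsilon)\leq d$. There is an absolute constant $C$ such that, whenever
\[
n\geq\exp\Bigl\{C\sqrt{dL\log(ed/L)}\Bigr\},
\]
we have $\Prob(e^{-\epsilon}\theta\leq\hat\theta\leq\theta)\geq9/10$ for every $f\in\mathcal F$ and $\theta>0$.
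\end{thm}

In particular, $\exp(C\sqrt d\log d)$ observations determine the volume of every convex body to within a factor $1+1/d$. No smoothness, symmetry or prior bound on the body is needed. Taking the median of $O(\log(1/\alpha))$ independent repetitions reduces the failure probability to $\alpha$. By contrast, \citet[Theorem~1]{KDR2019} show that the minimax squared Hellinger risk for estimating a uniform density on a convex body is at least $cn^{-2/(d+1)}$, which remains bounded away from zero at this sample size.

\section{A new lower bound}
\label{Sec:Lower}

We now construct random convex bodies that are hard to distinguish from a prescribed spherically symmetric density. Let $0<a\leq d/2$. Call a continuously differentiable function $V:[0,1]\to(0,d/8]$ \emph{$a$-admissible} if $(\log V)'$ is non-decreasing and takes values in $[a/2,a]$. For such a function, put
\[
m_V=\int_Be^{-V(\|x\|^2)}\,dx,\qquad
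p_V(x)=\frac{e^{-V(\|x\|^2)}}{m_V}\mathbbm 1_B(x).
\]

\begin{prop}
\label{Prop:Random}
Let $V$ be $a$-admissible, and suppose that $\kappa=de^{-a/96}$ is less than $1/100$. Then there is a random convex body $K\subseteq B$ with the following properties.
\begin{description}
\item[(a)] With probability at least $99/100$, we have $\bigl||K|/m_V-1\bigr|\leq10\sqrt\kappa$.
\item[(b)] If $X_1,\ldots,X_n$ are independent and uniform on $K$, conditional on $K$, then their unconditional joint density $q_V$ satisfies $\dtv(q_V,p_V^{\otimes n})\leq n\sqrt\kappa$.
\end{description}
\end{prop}

Adding a constant $\Delta$ to $V$ leaves $p_V$ unchanged, but multiplies $m_V$ by $e^{-\Delta}$. Admissibility allows such a shift where $V\geq\Delta$, though not where $V$ is much smaller. To detect the shift, one must therefore either collect about $e^{ca}$ observations, or wait for an observation near enough to the centre for $V$ to be small. The latter takes about $e^{cd/a}$ observations or more. Balancing the two gives the following result.

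\begin{thm}
\label{Thm:Lower}
There are absolute constants $c_0,c>0$ and $d_0$ such that, for $d\geq d_0$,
\[
\log\Nvol(d,\epsilon)\geq
\begin{cases}
c\sqrt{d\log(2+\sqrt d/\epsilon)} & \text{if } e^{-c_0d}\leq\epsilon\leq\sqrt d,\\[2pt]
cd/\epsilon & \text{if } \sqrt d<\epsilon\leq c_0d/\log d.
\end{cases}
\]
\end{thm}

Thus $d^p$ observations, for fixed $p\geq1$, cannot determine the volume to within a factor of $\exp\{cd/(p\log d)\}$. Theorems~\ref{Thm:Upper} and~\ref{Thm:Lower} together give our main conclusion.

\begin{cor}
\label{Cor:Main}
For $d\geq d_0$ and $e^{-c_0d}\leq\epsilon\leq1$, and with $L=\log(d/\epsilon)$,
\[
c\sqrt{dL}\leq\log\Nvol(d,\epsilon)\leq\log\Nlc(d,\epsilon)\leq C\sqrt{dL\log(ed/L)}.
\]
Moreover, for each fixed $p>0$, both $\Nvol(d,\epsilon)$ and $\Nlc(d,\epsilon)$ equal $\exp(d^{1/2+o(1)})$ as $d\to\infty$, uniformly over $d^{-p}\leq\epsilon\leq\sqrt d$.
\end{cor}

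The bounds on $\log\Nvol$ agree up to a constant when $\epsilon$ is exponentially small in $d$. For fixed $\epsilon$ they differ by a factor of order $\sqrt{\log d}$, which we have not been able to remove. We also do not have an upper bound matching the second case of Theorem~\ref{Thm:Lower}.

\section{Other applications}
\label{Sec:Applications}

\subsection{Marginal likelihoods}
\label{Sec:Marginal}

Suppose that the product of a prior density and a likelihood is a log-concave function of a $d$-dimensional parameter, as in logistic regression with a Gaussian prior. If independent posterior draws are stored with the values of this product, then model~\eqref{Eq:Model} holds and $\theta$ is the marginal likelihood. The harmonic mean estimator uses exactly this information, as do its refinements based on~\eqref{Eq:GD}.

Corollary~\ref{Cor:Main} identifies the worst-case cost of all such methods over log-concave posteriors as $\exp(d^{1/2+o(1)})$, and shows that reciprocal importance sampling with a suitable list of auxiliary densities attains it. Recording derivatives of the log-posterior at the draws does not help, because these vanish in the examples behind Theorem~\ref{Thm:Lower}. The cost is polynomial when the function may be evaluated at freely chosen points \citep{LovaszVempala2006}.

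\subsection{Entropy estimation problems}
\label{Sec:Entropy}

Let $h(f)=-\int f\log f$. For the uniform density on $K$, this is $\log|K|$, so Theorem~\ref{Thm:Lower} applies to the estimation of $h(f)$ in model~\eqref{Eq:Model}. The corresponding upper bound holds as well.

\begin{cor}
\label{Cor:Entropy}
Under the conditions of Theorem~\ref{Thm:Upper}, and after increasing $C$ if necessary, the estimator $\hat h=\log\hat\theta-n^{-1}\sum_{i=1}^n\log Y_i$, computed from the untransformed values $Y_i$, satisfies $\Prob\{|\hat h-h(f)|\leq2\epsilon\}\geq4/5$.
\end{cor}

One might hope for the same sample size when only the $X_i$ are observed. Our last result rules this out, so the subexponential bound depends on knowing the density up to a constant at the sample points.

\begin{thm}
\label{Thm:Entropy}
Let $d\geq d_0$ and $1\leq\epsilon\leq c_0d/\log d$. Suppose that an estimator $\hat h$, based only on independent $X_1,\ldots,X_n\sim f$, satisfies $\Prob\{|\hat h-h(f)|\leq\epsilon\}\geq2/3$ for every $f\in\mathcal F$. Then $n\geq\exp(cd/\epsilon)$.
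\end{thm}

\section{Appendix}

In addition to the inequalities of Jensen, Hoeffding and Pinsker and the Gaussian Poincar\'e inequality, we use the following published results.
\begin{description}
\item[(F1)] For $f\in\mathcal F$, there is a convex $\varphi:\R^d\to\R$ such that, for any measurable selection $T(y)\in\partial\varphi(y)$, the vector $T(Z)$ has density $f$. At almost every $y$, the map $T$ is differentiable, its derivative $H(y)$ is symmetric and non-negative definite, and $f(T(y))\det H(y)=\phi(y)$. See \citet{Brenier1991}, \citet{McCann1997}, \citet[Theorems~2.12 and~4.8]{Villani2003} and \citet[Theorem~14.25]{Villani2009}.
\item[(F2)] If $\|T\|_\phi<\infty$ and $T=\sum_{j\geq0}T^{(j)}$ is the orthogonal expansion of $T$ into Hermite components of degree $j$, then the map in~\eqref{Eq:Tt} is $T_t=\sum_{j\geq0}(1-t)^{j/2}T^{(j)}$ \citep[Chapter~4]{Janson1997}.
\item[(F3)] If $f\in\mathcal F$ has mean zero and identity covariance matrix, then $f(y)\geq2^{-9d}\sup f$ for $\|y\|\leq1/9$, and $\int\|x\|^4f(x)\,dx\leq8^4d^2$ \citep[Theorems~5.14 and~5.22]{LovaszVempala2007}.
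\item[(F4)] If $X\sim f\in\mathcal F$, then $\log f(X)$ is square integrable, with variance at most $d$ \citep{FMW2016}.
\end{description}

\begin{prooftitle}{of Proposition~\ref{Prop:Basic}}
Write $\rho=\sqrt{1-t}$.

\textbf{(a)} Let $Z'$ be an independent copy of $Z$, and put $X=T(\rho Z+\sqrt t\,Z')$. Then $X\sim f$ and $T_t(Z)=\E(X\mid Z)$, so the claim follows from Jensen's inequality.

\textbf{(b)} For $z\in\R^d$, let $\xi_z=\rho z+\sqrt t\,Z$. Since $t<1$, the ratio of the density of $\xi_z$ to $\phi$ is bounded, locally uniformly in $z$, and so is each of its derivatives with respect to $z$. It follows that $T_t$ is infinitely differentiable and, using (F4), that $T(\xi_z)$ and $\log f(T(\xi_z))$ are integrable. By the Gaussian Poincar\'e inequality, $\varphi(Z)$ is square integrable. Hence $T_t$ is the gradient of $z\mapsto\rho^{-1}\E\varphi(\xi_z)$, and its derivative $J(z)$ is symmetric.

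For $u\in\R^d$ and $s>0$,
\[
\frac{u^T\{T_t(z+su)-T_t(z)\}}s=\E\,\frac{u^T\{T(\xi_z+s\rho u)-T(\xi_z)\}}s.
\]
The integrand on the right is non-negative, because $T$ is monotone. Letting $s\downarrow0$ and applying Fatou's lemma and (F1), we obtain $J(z)\geq\rho\,\E H(\xi_z)$. In particular, $H(\xi_z)$ is integrable. The log-determinant is increasing and concave on non-negative definite matrices, so
\begin{equation}
\label{Eq:Det}
\log\det J(z)\geq d\log\rho+\E\log\det H(\xi_z)
=d\log\rho+\E\log\phi(\xi_z)-\E\log f(T(\xi_z)).
\end{equation}
The right-hand side is finite, so $J(z)$ is positive definite for every $z$. By log-concavity of $f$,
\begin{equation}
\label{Eq:Jensen}
\log f(T_t(z))\geq\E\log f(T(\xi_z)).
\end{equation}
Also $\E\|\xi_z\|^2\leq\|z\|^2+td$, so that $\E\log\phi(\xi_z)\geq\log\phi(z)-td/2$, while $d\log\rho\geq-td$ because $t\leq1/2$. Adding~\eqref{Eq:Det} and~\eqref{Eq:Jensen} therefore gives
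\begin{equation}
\label{Eq:Key}
f(T_t(z))\det J(z)\geq e^{-2td}\phi(z).
\end{equation}
Since $J$ is positive definite everywhere, $T_t$ is a diffeomorphism onto an open set. Thus $T_t(Z)$ has the density $f_t$ that vanishes off this set and satisfies $f_t(T_t(z))=\phi(z)/\det J(z)$. The bound now follows from~\eqref{Eq:Key}.

\textbf{(c)} Take $Q^*=\sum_{j\leq k}\rho^jT^{(j)}$. By (F2) and orthogonality, $\|Q^*\|_\phi\leq\|T\|_\phi$ and $\|T_t-Q^*\|_\phi\leq\rho^k\|T\|_\phi\leq e^{-tk/2}\|T\|_\phi$.
\end{prooftitle}

\begin{prooftitle}{of Proposition~\ref{Prop:List}}
Let $\delta=1/(10d)$ and $U=W/\delta$, so that $\|U\|\leq\sqrt d\,b/\delta=1/30$. Let $g^*$ be the density of $(1-\delta)T_t(Z)+W$, namely
\[
g^*(y)=(1-\delta)^{-d}\,\E f_t\Bigl(\frac{y-\delta U}{1-\delta}\Bigr).
\]
If $y=(1-\delta)x+\delta U$, then log-concavity and the definition of $\mathcal F^\circ$ give
\[
f(y)\geq f(x)^{1-\delta}f(U)^\delta\geq2^{-9d\delta}f(x).
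\]
Since $(1-\delta)^d\geq9/10$, we deduce from Proposition~\ref{Prop:Basic}(b) that
\begin{equation}
\label{Eq:Dominated}
g^*\leq\tfrac{10}9\,2^{9/10}e^{2td}f\leq\Lambda f.
\end{equation}

Next, $\|T\|_\phi^2=\int\|x\|^2f\leq3d$. By Proposition~\ref{Prop:Basic}(c) and the choice of $k$, there is a polynomial map $Q^*$ of degree at most $k$ with $\|Q^*\|_\phi\leq\sqrt{3d}$ and $\|T_t-Q^*\|_\phi\leq\eta$. Choose $Q\in\mathcal Q$ within distance $\eta$ of $(1-\delta)Q^*$. Then $\|Q-(1-\delta)T_t\|_\phi\leq2\eta$.

The total variation distance between the distributions of $x+W$ and $x'+W$ is at most $\|x-x'\|_1/(2b)\leq150d^2\|x-x'\|$. Conditioning on $Z$, we find that
\[
\dtv(g_Q,g^*)\leq150d^2\,\E\|Q(Z)-(1-\delta)T_t(Z)\|\leq300d^2\eta=\epsilon/8.
\]
Together with~\eqref{Eq:Dominated}, this yields $\int\min(g_Q,\Lambda f)\geq\int\min(g_Q,g^*)\geq1-\epsilon/8$.
\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:Upper}}
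We first consider the pilot sample. An invertible affine transformation of the data changes the standardised observations only by an orthogonal matrix, and $\mathcal F^\circ$ is invariant under such matrices. We may therefore assume for this step that $f$ has mean zero and identity covariance matrix. Writing $\|\cdot\|_{\mathrm F}$ for the Frobenius norm, (F3) gives
\[
\E\|\bar X\|^2=\frac d{n_0},\qquad
\E\bigl\|\hat\Sigma+\bar X\bar X^T-I\bigr\|_{\mathrm F}^2\leq\frac{8^4d^2}{n_0}.
\]
By Markov's inequality, if $C_0$ is large enough, then with probability at least $19/20$ we have $\|\bar X\|\leq1/18$ and $I/2\leq\hat\Sigma\leq2I$. On this event, the transformed density has second moment at most $2(d+18^{-2})\leq3d$. Moreover, $\|y\|\leq1/30$ implies that $\|\bar X+\hat\Sigma^{1/2}y\|\leq1/9$. By (F3), the transformed density belongs to $\mathcal F^\circ$. We condition on such a pilot sample, and from now on write $f$ for the transformed density.

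For $v>0$ and $Q\in\mathcal Q$, the summands in the definition of $\Phi(v)$ are independent, take values in $[0,\Lambda]$ and have mean
\[
\mu_Q(v)=\int\min\{(v/\theta)g_Q,\Lambda f\}\leq v/\theta.
\]
Thus $\mu_Q(e^{-\epsilon}\theta)\leq e^{-\epsilon}\leq1-\epsilon/2$ for every $Q$. By Proposition~\ref{Prop:List}, $\mu_Q(\theta)\geq1-\epsilon/8$ for some $Q$. Hoeffding's inequality and a union bound show that
\[
\Phi(e^{-\epsilon}\theta)\leq1-3\epsilon/8\qquad\text{and}\qquad\Phi(\theta)\geq1-\epsilon/4,
\]
except on an event of probability at most $(|\mathcal Q|+1)\exp\{-n\epsilon^2/(32\Lambda^2)\}$. As $\Phi$ is non-decreasing, these two inequalities imply that $e^{-\epsilon}\theta\leq\hat\theta\leq\theta$. The exceptional probability is at most $1/20$ provided that
\begin{equation}
\label{Eq:n}
n\geq32\Lambda^2\epsilon^{-2}\log(40|\mathcal Q|).
\end{equation}

It remains to bound the right-hand side of~\eqref{Eq:n}. Write $M=\log(ed/L)\geq1$, so that $2td=\sqrt{dLM}$. Since $L\leq\log(\sqrt{3d}/\eta)\leq CL$, we have $L\leq k\leq CL/t\leq C\sqrt{dL/M}$. Hence
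\[
\log\binom{d+k}k\leq k\log\frac{e(d+k)}k\leq k\log\frac{2ed}L\leq2kM\leq C\sqrt{dLM}.
\]
Now $\log|\mathcal Q|\leq CLd\binom{d+k}k$ and $L\leq\sqrt{dLM}$. The logarithm of the right-hand side of~\eqref{Eq:n} is therefore at most $C\sqrt{dLM}$.
\end{prooftitle}

\begin{prooftitle}{of Proposition~\ref{Prop:Random}}
Abbreviate $m_V$, $p_V$ and $q_V$ to $m$, $p$ and $q$. Put $A=V(1)\leq d/8$ and $R^2=3d/a$, and define
\[
\chi(\tau)=R^2\{V(\tau)/A\}^{2/d},\qquad\tau\in[0,1].
\]
The derivative of $\log\chi$ is non-decreasing, with values in $[a/d,2a/d]$. Hence $\chi$ is convex, $R^2/e\leq\chi\leq R^2$ and $\chi'\geq aR^2/(ed)>1$. In particular, $\tau\mapsto\chi(\tau)-\tau$ is convex and increasing.

Let $\Pi$ be a Poisson process on $\R^d$ with constant intensity $\lambda=A/|RB|$. For $x\in B$, let $D_x$ be the open ball with centre $x$ and squared radius $\chi(\|x\|^2)$, so that $\lambda|D_x|=V(\|x\|^2)$. Define
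\begin{align*}
K'&=\{x\in B:D_x\cap\Pi=\emptyset\}\\
&=\bigcap_{w\in\Pi}\bigl\{x\in B:\chi(\|x\|^2)-\|x\|^2+2w^Tx-\|w\|^2\leq0\bigr\}.
\end{align*}
Each constraint is continuous and convex in $x$, and only the finitely many points of $\Pi$ in $(R+1)B$ matter. Thus $K'$ is closed and convex, and $\Prob(x\in K')=e^{-V(\|x\|^2)}$ for $x\in B$. Set $K=K'$ if $|K'|>0$, and $K=B$ otherwise.

For $x,y\in B$, let $r(x,y)=\lambda|D_x\cap D_y|$. By the parallelogram law, $D_x\cap D_y$ lies in a ball with squared radius $R^2-\|x-y\|^2/4$, so
\[
r(x,y)\leq A\Bigl(1-\frac{\|x-y\|^2}{4R^2}\Bigr)^{d/2}\leq Ae^{-a\|x-y\|^2/24}.
\]
Since $p\leq e^A/|B|$, any ball of radius $1/2$ has probability at most $2^{-d}e^A$ under $p$. Splitting according to whether or not $\|x-y\|\geq1/2$, we obtain for every $y\in B$ that
\begin{equation}
\label{Eq:Overlap}
\int e^{r(x,y)}p(x)\,dx\leq\exp(Ae^{-a/96})+2^{-d}e^{2A}\leq1+(2A+1)e^{-a/96}\leq1+\kappa.
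\end{equation}
Here we used $e^u\leq1+2u$ for $u\in[0,1]$, and $2^{-d}e^{d/4}\leq e^{-a/96}$.

\textbf{(a)} By Fubini's theorem and~\eqref{Eq:Overlap}, we have $\E|K'|=m$ and
\[
\E|K'|^2=m^2\iint e^{r(x,y)}p(x)p(y)\,dx\,dy\leq m^2(1+\kappa).
\]
By Chebyshev's inequality, $\bigl||K'|/m-1\bigr|\leq10\sqrt\kappa<1$ with probability at least $99/100$. On this event, $K=K'$.

\textbf{(b)} Fix $x_1,\ldots,x_n$ in the interior of $B$. Let $G=\bigcup_{i=1}^nD_{x_i}$, and let $E$ be the event that $\Pi\cap G=\emptyset$, or equivalently that every $x_i$ lies in $K'$. Then
\[
\Prob(E)=e^{-\lambda|G|}\geq\prod_{i=1}^ne^{-V(\|x_i\|^2)}=m^n\prod_{i=1}^np(x_i).
\]
Almost surely, no point of $\Pi$ lies on the boundary of $D_{x_1}$. On $E$, therefore, $K'$ almost surely contains a neighbourhood of $x_1$, and $K=K'$. Conditional on $E$, the process $\Pi$ is Poisson with intensity $\lambda$ on the complement of $G$, so
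\[
\E(|K'|\mid E)=\int_Be^{-\lambda|D_y\setminus G|}\,dy\leq m\int p(y)\prod_{i=1}^ne^{r(x_i,y)}\,dy.
\]
By Jensen's inequality,
\[
q(x_1,\ldots,x_n)\geq\Prob(E)\,\E(|K'|^{-n}\mid E)
\geq\prod_{i=1}^np(x_i)\,\biggl\{\int p(y)\prod_{i=1}^ne^{r(x_i,y)}\,dy\biggr\}^{-n}.
\]
A further application of Jensen's inequality, followed by~\eqref{Eq:Overlap}, gives
\[
\int p^{\otimes n}\log\frac{p^{\otimes n}}q
\leq n\log\int p(y)\biggl\{\int e^{r(x,y)}p(x)\,dx\biggr\}^ndy\leq n^2\kappa.
\]
The result follows from Pinsker's inequality.
\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:Lower}}
Set
\[
\Delta=3\epsilon,\qquad A=\max(\sqrt d/8,\,e\Delta),\qquad\ell=\log(A/\Delta)\geq1,\qquad a=\frac{d\sqrt\ell}{8A}.
\]
If $c_0$ is small enough and $d_0$ is large enough, then throughout the stated range of $\epsilon$,
\begin{equation}
\label{Eq:Range}
2A\leq d/8\qquad\text{and}\qquad2400\log\frac d{\min(\epsilon,1)}\leq a\leq d/2.
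\end{equation}
The first inequality is immediate, and the last holds because $a\leq\sqrt{d\ell}$ and $\ell\leq2c_0d$. For the middle one, suppose first that $\epsilon\leq1$. Then $A=\sqrt d/8$ and $\ell\geq L/4$, where $L=\log(d/\epsilon)\leq2c_0d$, so $a\geq\sqrt{dL}/2\geq L/\sqrt{8c_0}$. If $\epsilon>1$, then $a\geq d/(8A)\geq\min\{\sqrt d,(\log d)/(24ec_0)\}$.

It follows from~\eqref{Eq:Range} that
\begin{equation}
\label{Eq:Small}
\kappa=de^{-a/96}\leq e^{-a/100}\qquad\text{and}\qquad u:=10e^{-a/200}\leq\min(\epsilon,1)/20.
\end{equation}
Define $V_0(\tau)=Ae^{-a(1-\tau)}$ and
\[
V_1(\tau)=\begin{cases}
V_0(\tau)+\Delta & \text{if } V_0(\tau)\geq\Delta,\\
2\sqrt{\Delta V_0(\tau)} & \text{otherwise.}
\end{cases}
\]
The derivative of $\log V_1$ equals $aV_0/(V_0+\Delta)$ in the first case and $a/2$ in the second, and $V_1\leq2A$. Hence both $V_0$ and $V_1$ are $a$-admissible. For $j=0,1$, write $m_j$, $p_j$, $K_j$ and $q_j$ for the objects associated with $V_j$ in Proposition~\ref{Prop:Random}.

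We have $V_1\leq V_0+\Delta$, with equality when $\tau\geq1-\ell/a$. Since $p_1\leq e^{2A}/|B|$,
\[
\beta:=\int_{\|x\|^2<1-\ell/a}p_1(x)\,dx\leq\exp\Bigl(2A-\frac{d\ell}{2a}\Bigr)
=\exp(2A-4A\sqrt\ell)\leq e^{-2A\sqrt\ell}\leq e^{-a/4}.
\]
The last step uses $A^2\geq d/64$. By the equality case, $(1-\beta)m_1\leq e^{-\Delta}m_0$. Consequently,
\begin{equation}
\label{Eq:Ratio}
\frac{m_0}{m_1}\geq(1-\beta)e^\Delta\qquad\text{and}\qquad
p_1\geq\frac{e^{-\Delta}m_0}{m_1}\,p_0\geq(1-\beta)p_0.
\end{equation}
Thus $\dtv(p_0,p_1)\leq\beta$, and Proposition~\ref{Prop:Random}(b) gives
\begin{equation}
\label{Eq:TV}
\dtv(q_0,q_1)\leq n(\beta+2\sqrt\kappa)\leq3ne^{-a/200}.
\end{equation}

By Proposition~\ref{Prop:Random}(a), each of the events $\{|K_0|\geq(1-u)m_0\}$ and $\{|K_1|\leq(1+u)m_1\}$ has probability at least $99/100$. Moreover, $\beta\leq u$, so by~\eqref{Eq:Small} and~\eqref{Eq:Ratio},
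\[
\log\frac{(1-u)m_0}{(1+u)m_1}\geq3\epsilon-2\beta-3u>2\epsilon.
\]
Suppose that $\hat\theta$ satisfies~\eqref{Eq:Goal} for every convex body. Comparing $\hat\theta$ with the geometric mean of $(1-u)m_0$ and $(1+u)m_1$ yields a test between $q_0$ and $q_1$ whose two error probabilities are each at most $1/3+1/100$. Hence $\dtv(q_0,q_1)\geq3/10$. By~\eqref{Eq:TV} and~\eqref{Eq:Range}, we conclude that $n\geq e^{a/200}/10\geq e^{a/400}$.

Finally, if $\epsilon\leq\sqrt d$, then $A\leq9\sqrt d$ and
\[
\ell=\max\Bigl(1,\log\frac{\sqrt d}{24\epsilon}\Bigr)\geq c\log(2+\sqrt d/\epsilon),
\]
so $a\geq c\sqrt{d\log(2+\sqrt d/\epsilon)}$. If $\epsilon>\sqrt d$, then $a=d/(24e\epsilon)$.
\end{prooftitle}

\begin{prooftitle}{of Corollary~\ref{Cor:Main}}
For $\epsilon\leq1$, we have $\log(2+\sqrt d/\epsilon)\geq L/2$, so the lower bound follows from Theorem~\ref{Thm:Lower}. The upper bound follows from Theorem~\ref{Thm:Upper}, because $L\leq d$ in the stated range and $\log n_0\leq CL$. For $1\leq\epsilon\leq\sqrt d$, combine Theorem~\ref{Thm:Lower} with the inequality $\Nlc(d,\epsilon)\leq\Nlc(d,1)$.
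\end{prooftitle}

\begin{prooftitle}{of Corollary~\ref{Cor:Entropy}}
We have $h(f)=\log\theta-\E\log Y_1$, and $\mathrm{Var}(\log Y_1)\leq d$ by (F4). After increasing $C$, we may assume that $n\geq10d/\epsilon^2$. By Chebyshev's inequality, $n^{-1}\sum_{i=1}^n\log Y_i$ is then within $\epsilon$ of its mean with probability at least $9/10$. Theorem~\ref{Thm:Upper} and a union bound complete the proof.
\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:Entropy}}
Take $A=4\epsilon$, $a=d/(32\epsilon)$ and $V(\tau)=Ae^{-a(1-\tau)}$. If $c_0$ is small enough, then $V$ is $a$-admissible and $a\geq2400\log d$, so that $\kappa\leq e^{-a/100}$ and $10\sqrt\kappa\leq1/20$. Since $V$ is convex and increasing, $p_V\in\mathcal F$. For $X\sim p_V$,
\[
h(p_V)=\log m_V+\E V(\|X\|^2).
\]
Let $w$ and $F$ be the density and distribution function of $\|X\|^2$. Then $w(\tau)$ is proportional to $\tau^{d/2-1}e^{-V(\tau)}$ on $[0,1]$, so $w'/w\geq d/2-1-aA\geq d/4$ when $d\geq8$. Integrating gives $w\geq dF/4$, whence
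\[
\E(1-\|X\|^2)=\int_0^1F(\tau)\,d\tau\leq4/d.
\]
By Jensen's inequality, $\E V(\|X\|^2)\geq Ae^{-4a/d}\geq4\epsilon e^{-1/8}\geq3\epsilon$.

Let $K$ be the random body from Proposition~\ref{Prop:Random}. With probability at least $99/100$, the uniform density on $K$ has entropy $\log|K|\leq\log m_V+1/20$, and this upper bound is smaller than $h(p_V)-2\epsilon$. Thresholding $\hat h$ therefore yields a test between $p_V^{\otimes n}$ and $q_V$ with error probabilities at most $1/3$ and $1/3+1/100$. By Proposition~\ref{Prop:Random}(b), $n\sqrt\kappa\geq3/10$, and so $n\geq e^{a/400}$.
\end{prooftitle}

\end{document}
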